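# Morse index, buckling, and non-uniqueness of static vacuum extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** An and Huang proved that Bartnik's static extension problem is locally well-posed for an open dense set of members of a one-sided family of partly analytic boundaries. They conjectured that it is locally well-posed at every static vacuum exterior. We remove analyticity and show that any nested family in a compact region has only finitely many exceptions, their number being bounded by the Morse index of the ADM mass. Local uniqueness fails at every exception, and exceptions exist in dimension three, so the conjecture is false. In particular, there are Bartnik data on $S^2$, with positive Gauss and mean curvature and a fill-in of nonnegative scalar curvature, that have two non-isometric horizon-free static vacuum extensions.

## 1. Introduction

### Setting

Fix $n\ge3$, $\alpha\in(0,1)$ and a non-integer $q\in(\frac{n-2}2,n-2)$. Let $\delta$ be the Euclidean metric.

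An *exterior* is a connected $n$-manifold $E$ with compact connected boundary $\Sigma$ and one end, carrying a smooth pair $\mathbf g=(g,u)$ such that
$$u>0,\qquad u\,\mathrm{Ric}_g=\nabla^2u,\qquad \Delta u=0,\qquad (g-\delta,u-1)\in C^k_{-q}\ \text{ for all }k.$$
Decay of all derivatives can always be arranged by using harmonic coordinates at infinity. Subdomains carry the restricted pair. The unit normal $\nu$ points into $E$, and the *Bartnik data* are $\Pi(\mathbf g)=(g^\top,H_g)$. We often assume
$$\pi_1(E,\Sigma)=0,\tag{$\pi$}$$
that is, $\pi_1(\Sigma)\to\pi_1(E)$ is onto.

Let $\mathcal X$ be the space of vector fields that vanish on $\Sigma$ and differ from a Euclidean Killing field by an element of $C^{3,\alpha}_{1-q}$. Let $\operatorname{Ker}L$ be the space of solutions $\xi=(h,v)\in C^{2,\alpha}_{-q}$ of the linearized static equations with $\Pi'\xi=0$. Its elements $L_X\mathbf g=(L_Xg,Xu)$, $X\in\mathcal X$, are called *trivial*. Put
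$$\operatorname{nul}(E)=\dim\big(\operatorname{Ker}L/\{\text{trivial elements}\}\big).$$
Let $Q$ be the second variation of the ADM mass, normalized as in (2.1) below, on
$$\mathcal C(E)=\{h\in C^{2,\alpha}_{-q}: R'(h)=0,\ \Pi'h=0\}.$$
Let $\operatorname{ind}(E)$ be the largest dimension of a subspace on which $Q$ is negative definite.

### Previous results

Bartnik [B] conjectured that the boundary data of a compact 3-manifold with $R\ge0$ and $H>0$ have a unique static vacuum extension.

An and Huang [AH24, Theorem 3] proved that $\operatorname{nul}(E)=0$ implies *local well-posedness*: nearby data have a nearby static extension, locally unique up to diffeomorphisms fixing $\Sigma$. They conjectured that local well-posedness always holds [AH24, Conjecture 2]. The best results I know are the following.

* **General backgrounds.** In a smooth one-sided family $E_t$, one has $\operatorname{nul}(E_t)=0$ for an open dense set of $t$. This requires each boundary to contain an analytic, strictly moving open piece $\hat\Sigma_t$ with $\pi_1(E_t,\hat\Sigma_t)=0$ [AH24, Theorems 5 and 7].
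* **Schwarzschild.** For $n=3$ and every real mass, the exterior of each sphere of symmetry has nullity zero [AAEH, Theorem 2]. See also [E].
* **Stable backgrounds.** Strict stability of the mass implies local well-posedness on exterior subdomains, and local minimality of the mass. This applies to Euclidean exteriors [AH26].

On the negative side, Anderson and Jauregui [AJ] found data with no mass minimizer, and Anderson [A] showed that Bartnik's existence-and-uniqueness conjecture is not true in general. Failure of uniqueness is also discussed in the early preprint [AK], which is not used here. I know of no earlier counterexample to local well-posedness, nor to uniqueness in the class of data in Theorem C.

### New results

An *outward family* is a smooth family of exteriors $E_t$ in one static manifold whose boundaries move with strictly positive speed along $\nu$. We identify $E_t$ with $E_0$ by a smooth family of diffeomorphisms equal to the identity near infinity. This gives static pairs $\mathbf g_t$ on $E_0$.

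**Theorem A.** *Every exterior $E$ has finite index and nullity. If $\operatorname{int}E\supset E_1\supsetneq\dots\supsetneq E_k$ are exteriors satisfying $(\pi)$, then*
$$\operatorname{ind}(E_k)+\sum_{i=1}^k\operatorname{nul}(E_i)\le\operatorname{ind}(E).\tag{1.1}$$
*For an outward family satisfying $(\pi)$,*
$$\operatorname{ind}(E_0)-\operatorname{ind}(E_1)=\sum_{0<t\le1}\operatorname{nul}(E_t).\tag{1.2}$$

A family as in [AH24, Theorem 7] is strictly nested and lies in the interior of a slightly larger exterior. So its exceptional set is **finite**, rather than merely nowhere dense. Moreover, (1.1) needs no analyticity, no regularity in the parameter, and only the weaker topological condition $(\pi)$. The boundaries may touch.

**Corollary.** *An exterior satisfying $(\pi)$ has index and nullity zero, whatever the shape of its boundary, if it lies*

1. *outside a fixed sufficiently large coordinate sphere of a given static vacuum end, or*
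2. *in the region $r>\max(0,2m)$ of a three-dimensional Schwarzschild manifold of any mass $m\in\mathbb R$.*

**Theorem B.** *Let $E_t$, $|t|\le1$, be an outward family satisfying $(\pi)$, with $\operatorname{nul}(E_0)>0$. Then there are $t_j\to0$ and static pairs $\mathbf g'_j\to\mathbf g_0$ in $C^{2,\alpha}_{-q}$ such that $\mathbf g_j'$ and $\mathbf g_{t_j}$ have the same Bartnik data but different Cauchy data $(u,\nu u,A)$ on $\Sigma$, where $A$ is the second fundamental form.*

Such pairs are not related by a diffeomorphism fixing $\Sigma$. Hence, for an exterior satisfying $(\pi)$ in the interior of a static manifold, local well-posedness holds **if and only if** the nullity vanishes.

For a metric on $S^2$ of positive Gauss curvature, let $H_0$ be the mean curvature of its isometric embedding in $\mathbb R^3$.

**Theorem C.** *Let $n=3$ and $0<\eta<1$. Each of the following occurs for some exterior $E\cong\mathbb R^3\setminus B_1$ whose boundary has positive Gauss curvature and satisfies $(1-\eta)H_0<H<H_0$.*

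1. *Local well-posedness fails at $E$.*
2. *The data of $E$ have a second static vacuum extension on $\mathbb R^3\setminus B_1$, not isometric to the first.*
3. *There are scalar-flat metrics arbitrarily close to that of $E$, equal to it near $\Sigma$, with smaller ADM mass.*

*In each case the data bound a 3-ball with $R\ge0$. All the extensions are foliated by strictly mean-convex spheres. In particular they have outer-minimizing boundary and contain no closed minimal surface.*

The examples are exteriors of thin spheroids in Zipoy–Voorhees metrics. The mechanism is the buckling of a thin rod under its own gravity. I do not prove that the two extensions in part 2 have different masses.

## 2. Tools

Result numbers from [AH24] refer to its arXiv version. Let $\mathbb V$ and $\mathbb F$ be the spaces of pairs (symmetric 2-tensor, function) of class $C^{2,\alpha}_{-q}$ and $C^{0,\alpha}_{-q-2}$. Let $\mathbb B=C^{2,\alpha}(\Sigma)\times C^{1,\alpha}(\Sigma)$ be the space of boundary data. Using the metric, we regard elements of $\mathbb F$ as densities, paired with $\mathbb V$ by integration. This pairing $\langle\cdot,\cdot\rangle$ converges since $2q+2>n$.

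The Regge–Teitelboim functional and its gradient are
$$\mathcal L(\mathbf g)=2(n-1)\omega_{n-1}m_{\rm ADM}(g)-\int_EuR_g\,dv_g,$$
$$\mathcal E(\mathbf g)=\big(u\,\mathrm{Ric}-\tfrac12uRg-\nabla^2u+(\Delta u)g,\ -R\big).$$
In $\mathcal L$, the two terms are combined before taking the limit at infinity. The static pairs are the zeros of $\mathcal E$. Let $P$ be the linearization of $\mathcal E$ at a static pair. We use the following facts from [AH24].

**(F1)** (Lemma 2.2, Proposition 2.4.) Along a curve with constant Bartnik data, $\frac d{ds}\mathcal L=\langle\mathcal E,\dot{\mathbf g}\rangle$. If $\Pi'\xi=\Pi'\xi'=0$, then $\langle P\xi,\xi'\rangle=\langle P\xi',\xi\rangle$.

**(F2)** (Proposition 2.6.) For every asymptotically flat pair with $u>0$ and every $X\in\mathcal X$, we have $\langle\mathcal E(\mathbf g),L_X\mathbf g\rangle=0$. At a static pair, $\langle P\xi,L_X\mathbf g\rangle=0$ for all $\xi\in\mathbb V$.

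**(F3)** (Lemmas 3.1, 3.3, 3.10, Corollary 3.4.) Put
$$G(h,v)=-\operatorname{div}h+\tfrac12d\operatorname{tr}h+u^{-1}dv+u^{-2}v\,du-u^{-1}h(\nabla u,\cdot),$$
$$\Gamma X=G(L_X\mathbf g)=-\Delta X-u^{-1}\nabla_{\nabla u}X+u^{-2}(Xu)\nabla u,$$
$$KY=\big(\tfrac12uL_Yg-\tfrac12\operatorname{div}(uY)g,\ u^{-1}Yu-\operatorname{div}Y\big).$$
Then $\Gamma:\mathcal X\to C^{1,\alpha}_{-q-1}$ is onto, with kernel of dimension $N=n(n+1)/2$. The operator
$$\xi\mapsto(P\xi+KG\xi,\ G\xi|_\Sigma,\ \Pi'\xi),\qquad\mathbb V\to\mathbb F\times C^{1,\alpha}(\Sigma)\times\mathbb B,$$
is elliptic and Fredholm of index zero.

This is the operator $L^{\mathsf G}$ of [AH24], with its interior components transformed by the pointwise isomorphism
$$(S_1,S_2)\mapsto\big(-S_1+\tfrac12(S_2+\operatorname{tr}S_1)g,\ (\operatorname{tr}S_1-S_2)/u\big).$$
Integration by parts gives $\langle KY,\xi\rangle=\int u\,(G\xi)(Y)$ for $Y\in C^{1,\alpha}_{-q-1}$ vanishing on $\Sigma$.

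**(F4)** (Appendix B, Corollary 3.11, Theorem 9.) Static pairs are analytic in the interior. So are elements of $\operatorname{Ker}L$, after adding a trivial element. If $h$ is analytic on a simply connected analytic Riemannian manifold, a solution of $L_Xg=h$ on a connected open subset extends to a global solution.

**(F5)** (Lemma 4.2.) If $(h,v)\in\operatorname{Ker}L$ and $h=L_Xg$ with $X\in C^{3,\alpha}_{\rm loc}$ and $X|_\Sigma=0$, then $(h,v)$ is trivial.

**(F6)** (Theorem 5.) Under $(\pi)$, an element of $\operatorname{Ker}L$ with vanishing linearized Cauchy data is trivial.

The second component of $P(h,v)$ is $-R'(h)$. So by (F1), for $h,k\in\mathcal C(E)$ the expression
$$Q(h,k)=\langle P(h,v),(k,w)\rangle\tag{2.1}$$
is symmetric and independent of $v$ and $w$. It vanishes if $k=L_Xg$ with $X\in\mathcal X$. We write $Q(h)=Q(h,h)$.

We also use standard weighted elliptic theory [LM, MP] for $\Lambda X=\operatorname{div}L_Xg$ and for $u\Gamma$. Both are formally self-adjoint, strongly elliptic up to sign, and asymptotic to constant-coefficient operators. Integration by parts shows that neither has a decaying Dirichlet kernel. The theory then gives:

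**(W)** The map $\Lambda:\mathcal X\to C^{1,\alpha}_{-q-1}$ is onto, with $N$-dimensional kernel. With Dirichlet conditions, $\Lambda$ and $u\Gamma$ map $C^{2,\alpha}_{-q-1}$ injectively onto closed subspaces of $C^{0,\alpha}_{-q-3}$. Each range is the annihilator of the Dirichlet kernel in the dual weight $q+3-n<1$, and that kernel lies in $\mathcal X$.

## 3. A finite-dimensional reduction

Let $\mathbf g_s$ be a family of static pairs on $E$, continuous in every $C^k_{-q}$. We work with $s$ near a fixed $s_0$ and usually suppress $s$. Constants are uniform in $s$.

**Lemma 3.1.** *There are $c>0$ and smooth compactly supported $F_1,\dots,F_J$ such that every divergence-free $h\in\mathcal C(E)$ satisfies*
$$Q(h)+\sum_i\langle F_i,h\rangle^2\ge c\|\nabla h\|_{L^2}^2.$$

*Proof.* Let $r\geq1$ equal $|x|$ near infinity. Write $\equiv$ for equality modulo terms bounded by
$$C\int_E\big(r^{-q-1}|h||\nabla h|+r^{-q-2}|h|^2\big)+C\int_\Sigma|h|^2.\tag{3.1}$$
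Put $f=\operatorname{tr}h$. Since $\operatorname{div}h=0$, we have $\mathrm{Ric}'(h)=-\frac12\Delta h-\frac12\nabla^2f+\mathrm{Rm}*h$. Therefore
$$2Q(h)\equiv\int_Eu|\nabla h|^2+\int_\Sigma u\big(\nabla_\nu h\cdot h+h(\nu,\nabla f)\big).$$

On $\Sigma$ we have $h^\top=0$ and $h(\nu,\nu)=f$. Put $\omega=h(\nu,\cdot)^\top$. The equations $\operatorname{div}h=0$ and $H'(h)=0$ give, modulo $O(|h|)$,
$$(\nabla_\nu h)(\nu,\cdot)^\top=0,\qquad(\nabla_\nu h)(\nu,\nu)=-\operatorname{div}_\Sigma\omega,\qquad\nu f=\operatorname{div}_\Sigma\omega.$$
Also $R'(h)=0$ reads $\Delta f=-\mathrm{Ric}\cdot h$. So the boundary integral is
$$\equiv\int_\Sigma u\,\omega(\nabla^\Sigma f)\equiv-\int_\Sigma uf\,\nu f\equiv\int_Eu|\nabla f|^2.$$
Thus $2Q(h)\equiv\int u(|\nabla h|^2+|\nabla f|^2)$.

By the Hardy and trace inequalities, for any $\theta>0$ the error (3.1) is at most $\theta\|\nabla h\|^2_{L^2}+C_\theta\|h\|^2_{L^2(D)}$ for some compact $D$. By Rellich's theorem, the last term is at most $\theta\|\nabla h\|_{L^2}^2+\sum\langle F_i,h\rangle^2$ for finitely many smooth compactly supported $F_i$. ∎

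**Lemma 3.2.** *There is a map $\ell h=(\langle\tilde F_i,h\rangle)_{i\le J}$, with $\tilde F_i\in C^{0,\alpha}_{-q-2}$ continuous in $s$, such that $\ell(L_Xg)=0$ for $X\in\mathcal X$ and*
$$Q(h)+|\ell h|^2\ge0\quad\text{on }\mathcal C(E).$$
*Equality holds only if $h=L_Xg$ with $X\in\mathcal X$.*

*Proof.* Choose smooth compactly supported $F^0_j$ and a basis $X_j$ of $\ker\Lambda\subset\mathcal X$, continuous in $s$, with $\langle F^0_i,L_{X_j}g\rangle=\delta_{ij}$. By (W), each $h$ has a representative $\hat h=h+L_Xg$ with $\operatorname{div}\hat h=0$ and $\langle F_j^0,\hat h\rangle=0$.

Put $F_i'=F_i-\sum_j\langle F_i,L_{X_j}g\rangle F_j^0$. Then $\operatorname{div}F_i'$ annihilates $\ker\Lambda$. By (W) there is a unique $W_i\in C^{2,\alpha}_{-q-1}$ with $W_i|_\Sigma=0$ and $\Lambda W_i=\operatorname{div}F_i'$. It depends continuously on $s$. Set $\tilde F_i=F_i'-L_{W_i}g$.

The tensor $\tilde F_i$ is divergence-free, so it annihilates $L_Xg$ for $X\in\mathcal X\cap C^{3,\alpha}_{1-q}$. The tensor $L_{W_i}g$ annihilates all divergence-free tensors in $C^{2,\alpha}_{-q}$, so $\tilde F_i$ also annihilates each $L_{X_j}g$. In both integrations by parts, the term at infinity is $O(r^{n-2-2q})$ and vanishes in the limit.

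These two kinds of vector fields span $\mathcal X$. Hence $\langle\tilde F_i,h\rangle=\langle\tilde F_i,\hat h\rangle=\langle F_i,\hat h\rangle$. Now apply Lemma 3.1 to $\hat h$. ∎

Write $\ell(h,v)=\ell h$ and $\ell^*a=(\sum a_i\tilde F_i,0)$. Choose smooth compactly supported pairs $Z=(Z_1,\dots,Z_N)$ such that $X\mapsto\langle Z,L_X\mathbf g\rangle$ is an isomorphism $\ker\Gamma\to\mathbb R^N$. Let $\mathbb Y=\{Y\in C^{1,\alpha}_{-q-1}:Y|_\Sigma=0\}$.

**Lemma 3.3.** *The map*
$$\mathbb L(\xi,Y,c)=\big(P\xi+\ell^*\ell\xi+KY+c\cdot Z,\ G\xi,\ \langle Z,\xi\rangle,\ \Pi'\xi\big)$$
*is an isomorphism $\mathbb V\times\mathbb Y\times\mathbb R^N\to\mathbb F\times C^{1,\alpha}_{-q-1}\times\mathbb R^N\times\mathbb B$. Moreover, $(R',\Pi'):C^{2,\alpha}_{-q}\to C^{0,\alpha}_{-q-2}\times\mathbb B$ has a bounded right inverse.*

*Proof.* On $\mathbb V\times C^{1,\alpha}_{-q-1}$ consider
$$(\xi,Y)\mapsto(P\xi+KY,\ G\xi-Y,\ Y|_\Sigma,\ \Pi'\xi).$$
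Eliminating $Y$ and using (F3) shows that it is Fredholm of index zero. Replace $\xi$ by $\xi+L_{\Gamma^{-1}Y}\mathbf g$, where $\Gamma^{-1}$ is a bounded right inverse. This changes the second entry to $G\xi$ and leaves the others unchanged. The trace map is onto, so restricting to $Y\in\mathbb Y$ and dropping the third entry preserves the index. The remaining changes are of finite rank and add $N$ dimensions on each side. So $\mathbb L$ has index zero.

Next we claim that
$$P\xi+KY+c\cdot Z\in\operatorname{range}\ell^*\quad\Longrightarrow\quad c=0,\ Y=0,\ R'(h)=0.\tag{3.2}$$
Pairing with $L_X\mathbf g$ gives $\int u\,Y\cdot\Gamma X+c\cdot\langle Z,L_X\mathbf g\rangle=0$. Taking $X\in\ker\Gamma$ gives $c=0$, and surjectivity of $\Gamma$ then gives $Y=0$. The function component now gives $R'(h)=0$.

Suppose $\mathbb L(\xi,Y,c)=0$. By (3.2), $Y=0$, $c=0$ and $h\in\mathcal C(E)$. Pairing with $\xi$ gives $Q(h)+|\ell h|^2=0$. Thus $h=L_Xg$ and $P\xi=0$, so $\xi$ is trivial by (F5). The conditions $G\xi=0$ and $\langle Z,\xi\rangle=0$ force $\xi=0$. Hence $\mathbb L$ is an isomorphism.

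By (3.2), $\mathbb L^{-1}(0,0,0,\beta)$ yields $h$ with $R'(h)=0$ and $\Pi'h=\beta$. An arbitrary value of $R'$ is attained using $R'(\phi g)=-(n-1)\Delta\phi$ and the Dirichlet problem. ∎

**Proposition 3.4.** *There are a ball $B\subset\mathbb R^J$ about $0$ and maps $\xi_s:B\to\mathbb V$, $\varphi_s:B\to\mathbb R$ with $\xi_s(0)=0$. They are smooth in $a\in B$, with all $a$-derivatives jointly continuous in $(s,a)$, and satisfy:*

1. *$\Pi(\mathbf g_s+\xi_s(a))=\Pi(\mathbf g_s)$ and $\nabla\varphi_s(a)=a-\ell\xi_s(a)$.*
2. *If $\nabla\varphi_s(a)=0$, then $\mathbf g_s+\xi_s(a)$ is static vacuum.*
3. *The Hessian $D^2\varphi_s(0)$ has index $\operatorname{ind}(\mathbf g_s)$. The map $D\xi_s(0)$ sends its kernel isomorphically onto a complement of the trivial elements in $\operatorname{Ker}L$.*

*Proof.* By Lemma 3.3 and the implicit function theorem, we can solve
$$\mathcal E(\mathbf g_s+\xi)+\ell^*(\ell\xi-a)+KY+c\cdot Z=0,$$
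$$G\xi=0,\qquad\langle Z,\xi\rangle=0,\qquad\Pi(\mathbf g_s+\xi)=\Pi(\mathbf g_s)$$
for $(\xi,Y,c)$ in terms of $(s,a)$. Define
$$\varphi_s(a)=\mathcal L(\mathbf g_s+\xi_s(a))+\tfrac12|\ell\xi_s(a)-a|^2.$$
The term $KY+c\cdot Z$ annihilates every $a$-derivative of $\xi_s$. So (F1) gives (1).

For (2), put $\mathbf g'=\mathbf g_s+\xi$. At a critical point $\mathcal E(\mathbf g')=-KY-c\cdot Z$, and (F2) gives
$$\langle KY+c\cdot Z,\ L_X\mathbf g'\rangle=0\qquad(X\in\mathcal X).\tag{3.3}$$
For compactly supported $X$, this is the weak form of a second-order system for $Y$ with a compactly supported source of size $O(|c|)$. Its operator differs from $u\Gamma$ by $O(\|\xi\|)$ in the operator norm $C^{2,\alpha}_{-q-1}\to C^{0,\alpha}_{-q-3}$. Schauder theory and (W) give $\|Y\|_{C^{2,\alpha}_{-q-1}}\le C|c|$.

Now let $X$ run through a basis of $\ker\Gamma$ in (3.3). Since $\langle KY,L_X\mathbf g_s\rangle=0$ and $\|L_X\xi\|_{C^0_{-q}}\le C\|\xi\|$, we get $|c|\le C\|\xi\||c|$. If $B$ is small, then $c=0$ and $Y=0$. This proves (2).

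For (3), let $\zeta_a=(h_a,v_a)=D\xi_s(0)a$. By (3.2), $P\zeta_a=\ell^*(a-\ell h_a)$ and $h_a\in\mathcal C(E)$. So $h_a$ is a critical point of the convex function $Q(h)+|\ell h-a|^2$ on $\mathcal C(E)$, and
$$D^2\varphi_s(0)(a,a)=a\cdot(a-\ell h_a)=\min_{h\in\mathcal C(E)}\big(Q(h)+|\ell h-a|^2\big).$$
Thus $\ell$ maps $Q$-negative subspaces injectively to negative subspaces of the Hessian, and $a\mapsto h_a$ does the reverse. The indices therefore agree.

If $a$ is in the kernel of the Hessian, then $a=\ell\zeta_a$ and $P\zeta_a=0$. This $\zeta_a$ is trivial only if $a=0$. Conversely, by (F3) each class in $\operatorname{Ker}L$ has a representative $\zeta$ with $G\zeta=0$ and $\langle Z,\zeta\rangle=0$. By Lemma 3.3, $\zeta=\zeta_a$ for $a=\ell\zeta$. ∎

In particular, index and nullity are finite. By continuity of the Hessian, for $s$ near $s_0$,
$$\operatorname{ind}(\mathbf g_{s_0})\le\operatorname{ind}(\mathbf g_s)\le\operatorname{ind}(\mathbf g_{s_0})+\operatorname{nul}(\mathbf g_{s_0}).\tag{3.4}$$

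## 4. Proof of Theorem A

We follow the idea of Smale's index theorem [S]: extend kernel elements by zero and use unique continuation. Inheritance of strict stability by subdomains appears in [AH26].

Let $\tilde{\mathcal C}(E)$ consist of the locally Lipschitz tensors $h$ that are $C^{2,\alpha}_{-q}$ outside a compact subset of $\operatorname{int}E$, satisfy $\Pi'h=0$, and solve $R'(h)=0$ as distributions. Define $Q(h,k)=\langle P(h,0),(k,0)\rangle$ on this space, using the $H^{-1}$–$H^1$ pairing on the compact part.

**Lemma 4.1.** *On $\tilde{\mathcal C}(E)$, the form $Q$ is symmetric and has index $\operatorname{ind}(E)$.*

*Proof.* Given $h$, mollify it on a compact set $D\subset\operatorname{int}E$. This gives $h_j\in C^{2,\alpha}_{-q}$, equal to $h$ off $D$, with $h_j-h\to0$ in $H^1$. Then $R'(h_j)$ is supported in $D$ and tends to zero in $H^{-1}$.

Solve $(n-1)\Delta\phi_j=R'(h_j)$ with $\phi_j$ vanishing on $\Sigma$ and at infinity. Then $\|\nabla\phi_j\|_{L^2}\to0$. Since $\phi_j$ is harmonic off $D$, it tends to zero in $C^{2,\alpha}_{-q}$ outside any neighborhood of $D$.

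Now $R'(h_j+\phi_jg)=0$ and $\Pi'(h_j+\phi_jg)\to0$. By Lemma 3.3, a correction tending to zero in $C^{2,\alpha}_{-q}$ puts this tensor in $\mathcal C(E)$. The bilinear form $Q$ is continuous along these approximations. This proves symmetry, and approximating a basis of a negative subspace proves the claim about the index. ∎

**Extension by zero.** Let $E'\subset\operatorname{int}E$ and $h\in\mathcal C(E')$. Add $L_Xg$, where on $\partial E'$
$$X=0,\qquad\nabla_\nu X=-h(\nu,\cdot)^\top-\tfrac12h(\nu,\nu)\nu.$$
Then all components of $h$ vanish on $\partial E'$, and its extension by zero $h^0$ is Lipschitz. The distribution $R'(h^0)$ is a measure on $\partial E'$ with density
$$(\operatorname{div}h-d\operatorname{tr}h)(\nu)=-2H'(h)=0.$$
Hence $h^0\in\tilde{\mathcal C}(E)$.

If $k\in\tilde{\mathcal C}(E)$ vanishes outside $E'$, it vanishes on $\partial E'$, and so $Q(h^0,k)=\int_{E'}P(h,0)\cdot(k,0)$. In particular $Q(h^0)=Q(h)$. If moreover $(h,v)\in\operatorname{Ker}L$ on $E'$, then $P(h,0)=((R')^*v,0)$. Testing $R'(k)=0$ against an extension of $v$ gives
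$$Q(h^0,k)=0.\tag{4.1}$$

**Lemma 4.2.** *Let $E$ satisfy $(\pi)$ and let $(h,v)\in\operatorname{Ker}L$. Suppose that near some $p\in\Sigma$ we have $h=L_Xg$, with $X\in C^{3,\alpha}$ vanishing on $\Sigma$. Then $(h,v)$ is trivial.*

*Proof.* By (F4) we may assume that $h$ is analytic in the interior, and extend $X$ to the interior of the universal cover $\tilde E$. Any solution of $L_Xg=h$ satisfies an identity of the form
$$\nabla^2X=\mathrm{Rm}*X+g*\nabla h\tag{4.2}$$
[AH24, Lemma 2.7]. So $X$ is $C^{3,\alpha}$ up to $\partial\tilde E$, which is connected by $(\pi)$.

Write $X=f\nu+X^\top$ on the boundary. The condition $\Pi'h=0$ reads
$$L_{X^\top}g^\top+2fA=0,\qquad\Delta_\Sigma f+(|A|^2+\mathrm{Ric}(\nu,\nu))f=X^\top H.$$
As in [AH24, Lemma 4.2], apply the Bianchi operator of $\Sigma$ to the first equation. We obtain a homogeneous system for $(f,X^\top)$ with principal part $\Delta_\Sigma$. Aronszajn's unique continuation theorem gives $X=0$ on $\partial\tilde E$.

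The difference between $X$ and any deck translate is a Killing field vanishing on a hypersurface, hence zero. So $X$ descends to $E$, and (F5) applies. ∎

**Proof of (1.1).** Choose a maximal negative subspace $W_-\subset\mathcal C(E_k)$. For each $i$, choose a complement $W_i$ of the trivial elements in $\operatorname{Ker}L$ on $E_i$. Arrange that all metric components vanish on the respective boundaries.

Let $W=W_-\oplus W_1\oplus\dots\oplus W_k$, and let $\iota:W\to\tilde{\mathcal C}(E)$ add the zero extensions of the metric components. By (4.1), $Q(\iota w)=Q(w_-)$.

Suppose that $\dim W>\operatorname{ind}(E)$. Let $V\subset\tilde{\mathcal C}(E)$ be a maximal negative subspace. By Lemma 4.1, some $w\ne0$ has $h:=\iota w$ in the $Q$-orthogonal complement $V^\perp$. Since $Q\ge0$ on $V^\perp$, we get $w_-=0$ and $Q(h)=0$. By Cauchy–Schwarz, $h$ is $Q$-orthogonal to $V^\perp$, and hence to all of $\tilde{\mathcal C}(E)$.

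The bounded functional $h'\mapsto\langle P(h',0),(h,0)\rangle$ therefore vanishes on the kernel of the surjection $(R',\Pi')$, and so factors through it. Restricting to test tensors $h'$, we find a distribution $v$ on $\operatorname{int}E$ with
$$P(h,v)=0.$$

Let $i$ be the least index with $w_i\ne0$. Choose $p\in\partial E_i\setminus E_{i+1}$, where $E_{k+1}=\emptyset$. Such a point exists: otherwise $\partial E_i\subset\partial E_{i+1}$, and connectedness gives $E_i=E_{i+1}$. Take a small ball $B$ about $p$, disjoint from $E_{i+1}$, with $B\setminus E_i$ connected. Then $h=0$ on $B\setminus E_i$, and $h$ is the metric component of $w_i$ on $B\cap E_i$.

After shrinking $B$, solve the elliptic system $\Gamma X=-G(h,v)$ in distributions. The pair $(h,v)+L_X\mathbf g$ is annihilated by $P+KG$, an elliptic operator with analytic coefficients. So $h+L_Xg$ is analytic on $B$. It equals $L_Xg$ on $B\setminus E_i$, where $X$ is consequently smooth. By (F4), $h+L_Xg=L_{X_1}g$ on $B$, with $X_1=X$ on $B\setminus E_i$.

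Thus $h=L_{X'}g$, where $X'=X_1-X$ vanishes on $B\setminus E_i$. Since $h$ is Lipschitz, elliptic regularity gives $X'\in C^1$. Hence $X'=0$ on $B\cap\partial E_i$, and (4.2) gives $X'\in C^{3,\alpha}_{\rm loc}(B\cap E_i)$. By Lemma 4.2, $w_i$ is trivial, a contradiction. ∎

**Proof of (1.2).** By (1.1), the sum is finite, and $\operatorname{ind}(E_t)\ge\operatorname{ind}(E_{t'})+\operatorname{nul}(E_{t'})$ for $t<t'$. Combine this with (3.4). The index equals $\operatorname{ind}(E_{t_0})$ just to the right of any $t_0$, and equals $\operatorname{ind}(E_{t_0})+\operatorname{nul}(E_{t_0})$ just to the left. Summing the jumps gives (1.2). ∎

**Euclidean exteriors.** A Euclidean exterior $\mathbb R^n\setminus\Omega$ satisfying $(\pi)$ has index and nullity zero. This is known [CM, AH26], and here is a short proof.

Extend $h\in\mathcal C$ by zero to $\mathbb R^n$. Let $\hat h_\perp(y)$ be the restriction of its Fourier transform to $y^\perp$. The equation $R'(h)=0$ says that $\operatorname{tr}\hat h_\perp=0$, and Plancherel's theorem gives
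$$Q(h)=\tfrac12\int|y|^2\big(|\hat h_\perp|^2-|\operatorname{tr}\hat h_\perp|^2\big)\,dy\ge0.$$
So the index is zero. Applying (1.1) inside the exterior of a small ball in $\Omega$ shows that the nullity is zero.

**Proof of the Corollary.** Rescale $\{|x|\ge1/s\}$ to $\{|x|\ge1\}$. As $s\to0$, the rescaled pairs converge to the Euclidean pair in every $C^k_{-q}$. By (3.4), exteriors of large coordinate spheres have index zero. Then (1.1) proves part 1.

In Schwarzschild, the exteriors of all spheres of symmetry have nullity zero [AAEH, Theorem 2]. By (1.2) and part 1, they all have index zero. Now (1.1) proves part 2. ∎

## 5. Proof of Theorem B

Apply Proposition 3.4 to $\mathbf g_t$ near $t=0$. By Theorem A, the origin is a nondegenerate critical point of $\varphi_t$ for small $t\ne0$. Its Morse indices for $t<0$ and $t>0$ differ by $\operatorname{nul}(E_0)>0$.

We use the classical variational bifurcation argument. If $0$ were the only critical point of $\varphi_t$ in a fixed ball for all small $t$, its critical groups would be independent of $t$ [MW, Chapter 8]. At a nondegenerate critical point these groups determine the Morse index, so this is impossible.

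Hence there are $(t_j,a_j)\to(0,0)$ with $a_j\ne0$ and $\nabla\varphi_{t_j}(a_j)=0$. The pairs
$$\mathbf g_j'=\mathbf g_{t_j}+\xi_{t_j}(a_j)$$
are static, converge to $\mathbf g_0$, and have the same Bartnik data as $\mathbf g_{t_j}$. They are smooth up to $\Sigma$ by elliptic regularity, since $G\xi_{t_j}(a_j)=0$ and the data are smooth.

Pass to a subsequence with $a_j/|a_j|\to a$. Then $\xi_{t_j}(a_j)/|a_j|\to\zeta=D\xi_0(0)a$ in $\mathbb V$, and $a=\ell\zeta$. By Proposition 3.4(3), $\zeta$ is a nontrivial element of $\operatorname{Ker}L$.

The Cauchy data are a $C^1$ function of the pair. If those of $\mathbf g'_j$ and $\mathbf g_{t_j}$ agreed for infinitely many $j$, the linearized Cauchy data of $\zeta$ would vanish. This contradicts (F6). ∎

## 6. A thin rod is unstable

From now on $n=3$.

### The background

Let $I=\{(0,0,z):|z|\le1\}$, let $d=\operatorname{dist}(\cdot,I)$, and let $r_\pm$ be the distances to the endpoints of $I$. In terms of cylindrical coordinates $(\rho,\phi,z)$, define spheroidal coordinates and a function $T$ by
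$$\rho=b\sin\theta,\quad z=\lambda\cos\theta,\quad\lambda=\sqrt{1+b^2}=\frac{r_++r_-}2,\quad T=1+\frac{\sin^2\theta}{b^2}=\frac{r_+r_-}{b^2}.$$
The Zipoy–Voorhees static vacuum solution of mass $m$ on $\mathbb R^3\setminus I$ [Z, V] is $g=e^{-2U}\gamma$, $u=e^U$, where
$$U=\frac m2\log\frac{\lambda-1}{\lambda+1}=-\frac m2\int_I\frac{dy}{|x-y|},\qquad\gamma=T^{-m^2}(d\rho^2+dz^2)+\rho^2d\phi^2.$$
For $m=0$ it is Euclidean. Let $E(m,\varepsilon)$ be the exterior $\{b\ge\varepsilon\}$. For small $\varepsilon$, its boundary lies in $\{d\le\varepsilon\}$.

**Proposition 6.1.** *Let $m=\varepsilon^{2/3}$. For small $\varepsilon$ there is $h\in\mathcal C(E(m,\varepsilon))$ with*
$$Q(h)=-\frac{4\pi}9m^2+o(m^2).$$
*It is tangent to a curve of scalar-flat metrics equal to $g$ near the boundary.*

We bend the rod into a circular arc. This lowers the Newtonian energy by an amount of order $m^2$. Keeping the metric fixed near the boundary costs only $\varepsilon^2=m^3$, up to logarithms.

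### Step 1: Norms

Write $A\lesssim B$ if $|A|\le C|\log\varepsilon|^CB$ with $C$ independent of $\varepsilon$. Put $\varrho=\varepsilon+d$ and $\langle x\rangle=1+|x|$. Let $|\cdot|_{k,\alpha;x}$ be the $C^{k,\alpha}$ norm of the Cartesian components on $B(x,\varrho(x)/4)$, after rescaling that ball to unit size. Define
$$\|\xi\|=\sup_x\langle x\rangle^q|\xi|_{2,\alpha;x},\qquad\|F\|'=\sup_x\varrho(x)^2\langle x\rangle^q|F|_{0,\alpha;x}.$$
For fixed $\varepsilon$, these are equivalent to the $C^{2,\alpha}_{-q}$ and $C^{0,\alpha}_{-q-2}$ norms on $\mathbb R^3$. Since $\frac12<q<1$,
$$\int\varrho^{-2}\langle x\rangle^{-2q}dx\lesssim1,\qquad\int\frac{\varrho(y)^{-2}\langle y\rangle^{-q}}{|x-y|}\,dy\lesssim\langle x\rangle^{-q}.$$
It follows that
$$\langle F,\xi\rangle\lesssim\|F\|'\|\xi\|,\qquad\|\mathcal K*F\|\lesssim\|F\|'\tag{6.1}$$
for any fixed kernel $\mathcal K$ that is smooth off $0$ and homogeneous of degree $-1$. For the second bound, apply the Schauder estimate to the part of $F$ near $B(x,\varrho(x)/4)$, and differentiate the kernel on the rest.

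### Step 2: Smoothing the background

Let $\mu$ be $\frac m2$ times arclength on $I$, convolved with a radial mollifier of radius $\varepsilon$. Put $\tilde U=-|x|^{-1}*\mu$. By the mean value property, $\tilde U=U$ for $d\ge\varepsilon$.

Put $\tilde\gamma=\delta+\chi_0(\gamma-\delta)$, where $\chi_0=0$ for $d\le\varepsilon$ and $\chi_0=1$ for $d\ge2\varepsilon$. Here and in Step 4, cutoffs have $j$-th derivatives $O(\varepsilon^{-j})$. We claim that
$$\|\tilde U\|\lesssim m,\qquad\|\tilde\gamma-\delta\|\lesssim m^2\le\varepsilon.\tag{6.2}$$

The first bound follows from $\|\mu\|'\le Cm$ and (6.1). For the second, note that
$$\gamma-\delta=f\,(d\rho^2+dz^2),\qquad f=T^{-m^2}-1,$$
$$\log T=\log(r_+r_-)-2\log(\lambda+1)-2U/m.$$
Hence $d^j\partial^jf\lesssim m^2\langle x\rangle^{-1}$ on $\{d\ge\varepsilon\}$ for each $j$. This suffices where $\rho\ge d/2$. The remaining region surrounds the axis beyond the ends of $I$. There $f$ is axisymmetric and vanishes on the axis, so $f/\rho^2$ is smooth and obeys the same bounds with an extra factor $d^{-2}$. Since $\rho\,d\rho=x_1dx_1+x_2dx_2$, (6.2) follows.

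Let $O$ be the box $\{|x_1|,|x_2|<3\varepsilon,\ |x_3|<1+3\varepsilon\}$. It contains $\partial E(m,\varepsilon)$. The metric $\tilde g=e^{-2\tilde U}\tilde\gamma$ equals $g$ outside $O$, and $\|\tilde g-\delta\|\lesssim m$.

### Step 3: Solving the constraint away from the rod

**Lemma 6.2.** *For small $\varepsilon$ there is a linear map $S$, from functions vanishing on $O$ to symmetric tensors vanishing on $O$, with $R'_{\tilde g}(Sf)=f$ and $\|Sf\|\lesssim\|f\|'$.*

*Proof.* We use the conic solution operators of Mao–Tao and Mao–Oh–Tao [MT, MOT]. If $\kappa\in C^\infty(S^2)$ has integral $1$, put
$$\mathcal K^{ab}(x)=\kappa(x/|x|)\,\frac{x^ax^b}{|x|^3}.$$
Then $\partial_a\partial_b\mathcal K^{ab}$ is the Dirac mass, because $\int_0^\infty r\,\partial_r^2\psi(r\omega)\,dr=\psi(0)$ for test functions $\psi$.

Write $O=\bigcap_{i=1}^6\{l_i<0\}$, with $l_i$ affine of unit gradient. Choose $\kappa_i$ supported in $\{\omega\cdot\nabla l_i>0\}$. Off $\bar O$ set $\chi_i=l_i^+/\sum_jl_j^+$, so that $|\nabla\chi_i|\le C/\operatorname{dist}(\cdot,O)$. If $f$ vanishes on $O$, then
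$$|f|\le C\|f\|'\varrho^{-2}\langle x\rangle^{-q}\big(\operatorname{dist}(\cdot,O)/\varrho\big)^\alpha.$$
These two bounds give $\|\chi_if\|'\le C\|f\|'$.

Each $\mathcal K_i*(\chi_if)$ is supported in $\{l_i\ge0\}$. Their sum $M$ therefore vanishes on $O$, and $\partial_a\partial_bM^{ab}=f$. So $S_0f=M-\frac12(\operatorname{tr}M)\delta$ satisfies $R'_\delta(S_0f)=f$, and $\|S_0f\|\lesssim\|f\|'$ by (6.1).

The operator $(R'_{\tilde g}-R'_\delta)S_0$ preserves vanishing on $O$ and has norm $\lesssim m$, which tends to zero. A Neumann series gives $S$. ∎

### Step 4: Bending

For small $s$, fix diffeomorphisms $\Phi_s$ of $\mathbb R^3$, smooth in $s$ and independent of $\varepsilon$, with $\Phi_0=\mathrm{id}$. Choose them equal to the identity outside $B_4$ and given on $B_2$ by
$$\Phi_s(x)=\Big(\frac{1-(1-sx_1)\cos sx_3}s,\ x_2,\ \frac{(1-sx_1)\sin sx_3}s\Big).$$
The flat metric $\delta_s=\Phi_s^*\delta$ equals $dx_1^2+dx_2^2+(1-sx_1)^2dx_3^2$ on $B_2$. For $x,y\in B_2$, put $r=|x-y|$ and $\zeta=x_3-y_3$. Then
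$$\begin{aligned}|\Phi_sx-\Phi_sy|^2&=r^2-\zeta^2+(1-sx_1)(1-sy_1)\frac4{s^2}\sin^2\frac{s\zeta}2\\&=r^2-s(x_1+y_1)\zeta^2+s^2\Big(x_1y_1\zeta^2-\frac{\zeta^4}{12}\Big)+O(s^3\zeta^2).\end{aligned}\tag{6.3}$$
Define
$$\tilde U_s(x)=-\int\frac{d\mu(y)}{|\Phi_sx-\Phi_sy|},\qquad k=\partial_s\delta_s|_{s=0},\qquad w=\partial_s\tilde U_s|_{s=0}.$$
Then $(\Delta_{\delta_s}\tilde U_s)\,dv_{\delta_s}=4\pi\mu$. Differentiating gives
$$\Delta w=\operatorname{div}\big(k(\nabla\tilde U)-\tfrac12(\operatorname{tr}k)\nabla\tilde U\big).\tag{6.4}$$
Thus $\|k\|\le C$, and $\|w\|\lesssim m$ by (6.1).

Let $\chi$ be a cutoff with $\chi=0$ on $\{d\le6\varepsilon\}\supset O$ and $\chi=1$ on $\{d\ge7\varepsilon\}$. On $\{d\le20\varepsilon\}$ we have $k=-2x_1dx_3^2$, and (6.3) gives $|w|\le C\varepsilon|\tilde U|$. The Schauder estimate for (6.4) at scale $\varepsilon$ then yields
$$\|(1-\chi)k\|\lesssim\varepsilon,\qquad\|(1-\chi)w\|\lesssim\varepsilon m.\tag{6.5}$$
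Consider the curve
$$\gamma_s=\tilde\gamma+\chi(\delta_s-\delta),\qquad U_s=\tilde U+s\chi w.$$
Let $\mathbf g_s$ be the pair on $E(m,\varepsilon)$ equal to $(e^{-2U_s}\gamma_s,e^{U_s})$ outside $O$ and to $\mathbf g$ inside $O$. Let $\xi_0=(h_0,v_0)$ be its derivative at $s=0$.

### Step 5: The variation is almost static

The expression $\mathcal E$ is a pointwise linear function of
$$\mathcal N(\gamma,U)=\big(\mathrm{Ric}_\gamma-2\,dU\otimes dU,\ \sqrt{\det\gamma}\,\Delta_\gamma U\big),$$
with coefficients smooth in $(\gamma,U)$. By flatness of $\delta_s$ and (6.4),
$$D\mathcal N_{(\delta,\tilde U)}(k,w)=\big(-2(d\tilde U\otimes dw+dw\otimes d\tilde U),\ 0\big),$$
which has norm $\|\cdot\|'\lesssim m^2$. Replacing $\delta$ by $\tilde\gamma$ changes this by $\lesssim m^2$, by (6.2). Replacing $(k,w)$ by $\chi(k,w)$ changes it by $\lesssim\varepsilon$, by (6.5). Therefore
$$\|P\xi_0\|'\lesssim\varepsilon,\qquad\text{and in particular}\qquad\|R'(h_0)\|'\lesssim\varepsilon.$$

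Put $h=h_0-SR'(h_0)$. It vanishes on $O$ and satisfies $R'(h)=0$, so $h\in\mathcal C(E(m,\varepsilon))$. Also $\|h-h_0\|\lesssim\varepsilon$. By (2.1), (6.1) and (F1),
$$Q(h)-\langle P\xi_0,\xi_0\rangle\lesssim\varepsilon^2,\qquad\langle P\xi_0,\xi_0\rangle=\partial_s^2\mathcal L(\mathbf g_s)|_{s=0}.\tag{6.6}$$

### Step 6: The second variation

For $g=e^{-2U}\gamma$ and $u=e^U$ we have
$$uR_g\,dv_g=(R_\gamma+4\Delta_\gamma U-2|dU|_\gamma^2)\,dv_\gamma.$$
The flux of $4\Delta_\gamma U$ at infinity cancels the contribution of $U$ to $16\pi m_{\rm ADM}(g)$. Our curve is constant on $O$, which contains $\operatorname{supp}\mu$. So, up to a constant independent of $s$,
$$\mathcal L(\mathbf g_s)=\mathcal H(\gamma_s)+\mathcal D(\gamma_s,U_s),$$
where
$$\mathcal H(\gamma)=16\pi m_{\rm ADM}(\gamma)-\int_{\mathbb R^3}R_\gamma\,dv_\gamma,\qquad\mathcal D(\gamma,U)=2\int_{\mathbb R^3}|dU|_\gamma^2\,dv_\gamma+16\pi\int U\,d\mu.$$
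All second derivatives below are taken at $s=0$.

*The term $\mathcal H$.* Put
$$p_s=\gamma_s-\delta_s=\tilde\gamma-\delta-(1-\chi)(\delta_s-\delta).$$
Then $\|\partial_s^jp_s\|\lesssim\varepsilon$ for $j\le2$. We have $\mathcal H(\delta_s)=0$, and the gradient of $\mathcal H$ is the Einstein tensor density $\mathrm{Ein}$. Thus
$$\mathcal H(\gamma_s)=\int_0^1\langle\mathrm{Ein}(\delta_s+\tau p_s),p_s\rangle\,d\tau.$$
Since $\mathrm{Ein}(\delta_s)=0$, the first factor and its first two $s$-derivatives have norm $\|\cdot\|'\lesssim\varepsilon$. By (6.1),
$$\partial_s^2\mathcal H(\gamma_s)\lesssim\varepsilon^2.\tag{6.7}$$

*The term $\mathcal D$.* Along the two curves in the next formula, the source term is affine in $s$. So the bounds on $p_s$, $\tilde U$, $w$ and $(1-\chi)w$ give
$$\partial_s^2\big[\mathcal D(\gamma_s,U_s)-\mathcal D(\delta_s,\tilde U+sw)\big]\lesssim\varepsilon m^2.\tag{6.8}$$
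The function $\tilde U_s=\tilde U+sw+O(s^2)$ minimizes the quadratic functional $\mathcal D(\delta_s,\cdot)$. Hence
$$\mathcal D(\delta_s,\tilde U+sw)=\mathcal D(\delta_s,\tilde U_s)+O(s^4)=-8\pi\iint\frac{d\mu(x)\,d\mu(y)}{|\Phi_sx-\Phi_sy|}+O(s^4).$$
On the support of $\mu\otimes\mu$, (6.3) gives
$$\partial_s^2\frac1{|\Phi_sx-\Phi_sy|}=\frac{\zeta^4}{12r^3}+O\Big(\frac{\varepsilon^2}r\Big).$$
The error integrates to $\lesssim\varepsilon^2m^2$. The main term is continuous, and $\mu/m$ converges weakly to half of arclength on $I$. Therefore
$$\partial_s^2\mathcal D(\delta_s,\tilde U+sw)=-8\pi\cdot\frac{m^2}{48}\int_{-1}^1\!\int_{-1}^1|z-z'|\,dz\,dz'+o(m^2)=-\frac{4\pi}9m^2+o(m^2).$$
Since $\varepsilon^2=m^3$, the errors in (6.6)–(6.8) are $o(m^2)$. This proves the formula for $Q(h)$.

Finally, the smooth map $h'\mapsto R(\tilde g+h')-R(\tilde g)$ sends tensors vanishing on $O$ to functions vanishing on $O$. By Lemma 6.2, its derivative at $0$ has a bounded right inverse. The implicit function theorem gives a curve in its zero set tangent to $h$. This proves Proposition 6.1. ∎

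## 7. Proof of Theorem C

Fix a small $\varepsilon$. We consider the spheroids $\{b=\text{const}\}$ in the range
$$0<m\le\varepsilon^{2/3},\qquad b\ge\varepsilon/2.\tag{7.1}$$

**Curvatures.** Put $p=1-m^2$ and $c=uT^{-p/2}b^{-2}>0$. In spheroidal coordinates,
$$g=u^{-2}\big(T^p(d\lambda^2+b^2d\theta^2)+b^2\sin^2\theta\,d\phi^2\big).$$
The function $u$ is constant on each spheroid, and $\nu=uT^{-p/2}\partial_\lambda$. Direct differentiation gives the mean and Gauss curvatures
$$H=c\Big((1+m^2)\lambda-2m+\frac{p\lambda}T\Big)>0,\qquad K_\Sigma=c^2\Big(m^2b^2+\frac{p\lambda^2}T\Big)>0.$$

Let $\sigma=(T^p-1)/(T-1)$, with $\sigma=p$ at the poles. The induced metric embeds in $\mathbb R^3$ as a convex surface of revolution. Its principal curvature along the parallels is $c\sqrt{b^2+\sigma}$, so
$$H_0=c\Big(\sqrt{b^2+\sigma}+\frac{m^2b^2+p\lambda^2/T}{\sqrt{b^2+\sigma}}\Big).$$
The mean value theorem gives $pT^{-m^2}\le\sigma\le p$, and hence $0\le1-\sigma\le m^2(1+\log T)$. In particular,
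$$\lambda-\frac{1-\sigma}\lambda\le\sqrt{b^2+\sigma}\le\lambda.$$
It follows that
$$H_0-H\ge c\Big(2m-\frac{1-\sigma+m^2}\lambda\Big)\ge cm\big(2-m(2+\log T)\big).$$

In the range (7.1) we have $T\le1+4\varepsilon^{-2}$, so $m(2+\log T)\to0$ uniformly as $\varepsilon\to0$. Thus $H<H_0$. Also $\sqrt{b^2+\sigma}/\lambda\to1$ uniformly, so $H/H_0\to1$. For small $\varepsilon$, all these spheroids satisfy $(1-\eta)H_0<H<H_0$.

**Fill-ins.** Let $\Omega\subset\mathbb R^3$ be the convex body bounded by the embedding. Choose a smooth $\psi_0$, positive inside $\Omega$ and zero on $\partial\Omega$, with outward normal derivative $(H-H_0)/4<0$.

Let $\beta\ge0$ be a nonincreasing cutoff, equal to $1$ near $0$, with support so small that $\nabla\psi_0\ne0$ on $\operatorname{supp}\beta(\psi_0)$. Put $\psi=\int_0^{\psi_0}e^{-Cy}\beta(y)\,dy$. For large $C$,
$$\Delta\psi\le e^{-C\psi_0}\beta(\psi_0)\big(\Delta\psi_0-C|\nabla\psi_0|^2\big)\le0.$$
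So $(1+\psi)^4\delta$ has $R\ge0$ on $\Omega$. It induces the given boundary metric, and its boundary mean curvature is $H_0+4\partial_\nu\psi=H$.

**No horizons.** On a fixed exterior in the range (7.1), the spheroids have mean curvature bounded below by a positive multiple of $1/|x|$. They remain strictly mean-convex for every metric sufficiently close in $C^{2,\alpha}_{-q}$. The maximum principle then excludes closed minimal surfaces. The divergence theorem, applied to the unit normal of the foliation, shows that the boundary is outer-minimizing.

**Part 3.** Take the scalar-flat curve $g_s$ of Proposition 6.1. Along it, $16\pi m_{\rm ADM}(g_s)=\mathcal L(g_s,u)$. At $s=0$ this has first derivative zero and second derivative $Q(h)<0$. So the mass is smaller for small $s\ne0$.

**Part 1.** The exteriors $E(m,\varepsilon)$, $0\le m\le\varepsilon^{2/3}$, form a continuous family on one simply connected manifold. At $m=0$ the index and nullity vanish. At $m=\varepsilon^{2/3}$ the index is positive. By (3.4), there is $m_*\in(0,\varepsilon^{2/3}]$ with
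$$\operatorname{nul}(E(m_*,\varepsilon))>0.$$
Apply Theorem B to the outward family $E_t=E(m_*,(1+t/2)\varepsilon)$. It shows that local uniqueness fails at $E(m_*,\varepsilon)$.

**Part 2.** Theorem B gives static pairs $\mathbf g_{t_j}$ and $\mathbf g'_j$ with the same Bartnik data. These are the data of a spheroid in the range (7.1). Both pairs converge to $\mathbf g_0$, so both have mean-convex foliations for large $j$. It remains to show that the metrics are not isometric.

The curvature $K_\Sigma$ is a strictly decreasing function of $T$, so every isometry of the boundary preserves the pair of poles. Its isometry group is therefore the evident $O(2)\times\mathbb Z_2$. Every element of this group extends to a symmetry of the Zipoy–Voorhees pair.

Suppose the two metrics were isometric. After composing with such a symmetry, the isometry would fix $\Sigma$ pointwise. Under this isometry, the difference $f$ of the two potentials would satisfy $\nabla^2f=f\,\mathrm{Ric}$ and tend to zero at infinity. Such an $f$ vanishes identically [HMM, Proposition B.4]. The two pairs would then have the same Cauchy data, contrary to Theorem B. ∎
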